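\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}

\title[Hidden symmetries and arithmeticity]{Hidden symmetries and arithmeticity for isometric actions of simple Lie groups}
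\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a noncompact simple Lie group $G$ with finite center act isometrically and strongly ergodically on a compact pseudoRiemannian manifold $M$. We allow any signature and any real rank, including the rank one groups for which cocycle superrigidity fails and nonalgebraic actions exist. We prove that if $G$ commutes with one ergodic diffeomorphism, then $M$ is finitely covered by an arithmetic double coset $K\backslash L/\Gamma$ on which $G$ acts by translations (Theorem A). The same holds if the hypotheses are satisfied on a tower of finite coverings of $M$ (Theorem B). This is an analogue for actions of Margulis' commensurator criterion for lattices. We deduce a classification theorem for irreducible actions of products that does not require property (T) (Theorem C).
\end{abstract}

\maketitle

\section{Introduction}

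Throughout, $G$ is a connected noncompact simple Lie group with finite center, and $M$ is a closed connected smooth manifold of dimension $n>0$. Unless we say otherwise, $G$ acts smoothly on $M$ and preserves a linear connection $\nabla$ and a smooth positive probability measure $\mu$. The main case is an isometric action for a pseudoRiemannian metric of arbitrary signature. We replace $G$ by a finite covering group whenever this is convenient.

We speak of a \emph{double coset action} if there are a connected Lie group $L$, a cocompact lattice $\Gamma\subset L$, a homomorphism $G\to L$, a compact subgroup $K\subset L$ that centralizes $G$ and acts freely on $L/\Gamma$, and a smooth $G$-equivariant finite covering
$$K\backslash L/\Gamma\longrightarrow M .$$
Let $\overline L$ be the quotient of $L$ by its largest amenable normal subgroup. It is semisimple, and the image $\overline\Gamma$ of $\Gamma$ is a lattice in it (see \cite{Geng} and \cite[5.17]{Rag}). We call the double coset action \emph{arithmetic} if all irreducible factors of $\overline\Gamma$ are arithmetic.

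Zimmer and Gromov asked to what extent ergodic actions that preserve a geometric structure are of this algebraic kind (see \cite{Z-ICM}, \cite{Gromov} and \cite{Fisher}). Quiroga-Barranco \cite{Quiroga} obtained a double coset, in any real rank, for topologically transitive isometric actions in which the metric of $M$ has the least possible index, that of the Killing form of $G$. The metric is then definite in the directions normal to the orbits. Without such a restriction, the usual way to control these directions is cocycle superrigidity. When all noncompact simple factors have real rank at least two, Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} obtained global models under hyperbolicity and accessibility assumptions, and Rodriguez Hertz and Wang \cite{RW} recently classified ergodic volume preserving analytic actions of lattices on an open dense set.

For groups such as $\mathrm{SO}_0(k,1)$, the expected conclusion is false. Take a cocompact lattice $\Delta\subset G$ that maps onto a nonabelian free subgroup of $\mathrm{SO}(2,1;\mathbb Z)$, for instance a surface group in $\mathrm{SO}_0(2,1)$. Then $G$ acts on $(G\times\mathbb T^3)/\Delta$ isometrically and with a spectral gap. The normal representation of $\Delta$ along the zero section has infinite kernel and unbounded image, and this cannot happen in a double coset action.

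Rank one lattices present the same difficulty, and Margulis \cite{Margulis} showed that the arithmetic ones are singled out by their hidden symmetries. We prove a criterion of this type for actions. Recall that an action is \emph{strongly ergodic} if $\mu(B_j)(1-\mu(B_j))\to0$ whenever $\mu(gB_j\triangle B_j)\to0$ for all $g\in G$. A spectral gap implies strong ergodicity.

\begin{thmA}
Suppose that the $G$-action on $M$ is strongly ergodic, and that the group of $C^1$ diffeomorphisms of $M$ commuting with $G$ is ergodic. Then the action is an arithmetic double coset action. Moreover, each of these diffeomorphisms lifts to an affine map of $L/\Gamma$.
\end{thmA}

In particular, one commuting ergodic diffeomorphism is enough. It is not assumed to preserve $\nabla$ or to have any hyperbolicity. There is no assumption of analyticity or on the dimension, and the conclusion holds on all of $M$.

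The action of $G$ on $G/\Gamma$ has a finite centralizer even if $\Gamma$ is arithmetic, because its symmetries appear only on finite coverings. To include them, consider a \emph{tower} $M=M_0\leftarrow M_1\leftarrow\cdots$ of connected $G$-equivariant finite coverings. Its inverse limit $X$ is a compact space laminated by coverings of $M$, and $\mu$ lifts canonically to a probability measure on $X$. A \emph{hidden symmetry} is a measure preserving homeomorphism of $X$ that commutes with $G$ and maps leaves to leaves by $C^1$ diffeomorphisms.

\begin{thmB}
Suppose that $M$ has a tower on whose inverse limit $G$ is strongly ergodic and the group of hidden symmetries is ergodic. Then the $G$-action on $M$ is an arithmetic double coset action.
\end{thmB}

In the converse direction, known results show that the semisimple congruence examples satisfy these hypotheses.

\begin{prop}\label{examples}
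Let $\mathbf H$ be a simply connected, almost $\Q$-simple, anisotropic group over $\Q$, and let $\Gamma$ be a torsion free congruence subgroup of $L=\mathbf H(\R)$. For any nontrivial homomorphism $G\to L$ and any compact subgroup $K\subset L$ centralizing $G$, the action on $K\backslash L/\Gamma$ preserves a pseudoRiemannian metric and satisfies the hypotheses of Theorem {\rm B}.
\end{prop}

The next result applies to irreducible actions of groups such as $\mathrm{SL}(2,\R)\times\mathrm{SL}(2,\R)$. Only the first factor has to preserve the connection or be strongly ergodic.

\begin{thmC}
Suppose that the $G$-action on $M$ is strongly ergodic and commutes with a smooth ergodic action of a simply connected semisimple Lie group $G'$ without compact factors. Then the action of $G\times G'$ is an arithmetic double coset action.
\end{thmC}

The proofs rest on two results. Theorem \ref{superrigid} is a cocycle superrigidity theorem in which an ergodic centralizer takes the place of higher rank, with no assumption on the algebraic hull. Theorem \ref{geometric} says that, in the presence of an invariant connection, the measurable frames produced by superrigidity form a smooth compact homogeneous bundle over all of $M$. Since the second result holds in rank one, it also has the following consequence in higher rank.

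\begin{cor}\label{subgroup}
Let $G_1$ be a connected simple linear Lie group of real rank at least two that acts smoothly and ergodically on $M$, preserving $\mu$. If some connected noncompact simple subgroup of $G_1$ preserves a linear connection, then the $G_1$-action is a double coset action.
\end{cor}

These theorems do not classify all isometric actions in rank one. The example above shows that the hypothesis on the centralizer cannot be omitted. We do not know whether strong ergodicity can be weakened to ergodicity.

Several ideas come from earlier work. The use of finite dimensional spaces of sections is Margulis' \cite{Margulis}. For irreducible actions of semisimple products, Lee \cite{Lee} showed that Lyapunov exponents are of algebraic origin, and Furman and Monod \cite{FuM} studied derivative cocycles of general product groups. Rigidity theorems for cocycles that exploit strong ergodicity or a spectral gap for one of two commuting actions are due to Hjorth and Kechris \cite{HK}, Popa \cite{Popa}, and Gaboriau, Ioana and Tucker-Drob \cite{GIT}. Our geometric argument combines the infinitesimal methods of Singer \cite{Singer} and Gromov \cite{Gromov} with Ratner's shearing \cite{Ratner}, in the form given by Einsiedler \cite{Eins}. Hidden symmetries of Riemannian metrics were studied by Farb and Weinberger \cite{FW}.

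Section \ref{prelim} collects facts on equivariant bundles. Sections \ref{lyap} and \ref{super} prove the superrigidity theorem, and Section \ref{geom}, which is independent of them, proves the geometric one. Theorems A and B are proved in Section \ref{AB} and Theorem C in Section \ref{C}. Section \ref{further} contains the proofs of Proposition \ref{examples} and Corollary \ref{subgroup}.

\section{Some preliminaries on equivariant bundles}\label{prelim}

In Sections \ref{prelim}--\ref{super}, $(X,\mu)$ is any standard probability space with an ergodic measure preserving $G$-action. By the Howe--Moore theorem the action is mixing. Hence unbounded one-parameter subgroups are ergodic, and $G$ is ergodic on every power $X^k$.

Bundles over $X$ are measurable and have finite dimensional fibers. We write $L^0(F)$ for the space of measurable sections of a vector bundle $F$, with the topology of convergence in measure. A \emph{symmetry} of a $G$-bundle is a bundle automorphism that commutes with $G$ and covers a measure preserving automorphism of $X$. A group of symmetries is \emph{ergodic} if it is ergodic on $X$. A section is \emph{finite} under a group if its translates span a finite dimensional space.

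We will often use Furstenberg's form of the Borel density theorem (see \cite[\S3.2]{Z-book}).

\begin{lemma}\label{borel}
Let $V$ be a finite dimensional $G$-module. Every $G$-invariant probability measure on $V$, or on a Grassmannian of $V$, is carried by the fixed points. In particular, every equivariant measurable map from $X$ to one of these spaces is constant.
\end{lemma}

\begin{lemma}\label{finite}
Let a group $Z$ act on a vector bundle $F$, covering an ergodic measure preserving action on $X$.
\begin{enumerate}
\item The $Z$-invariant sections form a finite dimensional space.
\end{enumerate}
If $F$ is a $G$-bundle and $Z$ acts by symmetries, then also:
\begin{enumerate}\setcounter{enumi}{1}
\item every $Z$-finite section is $G$-finite;
\item every section fixed by an unbounded one-parameter subgroup of $G$ is $G$-finite;
\item $Z$ is ergodic on $X\times X$.
\end{enumerate}
\end{lemma}

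\begin{proof}
Take a maximal family of invariant sections that are independent at almost every point. By ergodicity, any other invariant section is a pointwise combination of them with invariant, hence constant, coefficients. This proves (1).

If $V\subset L^0(F)$ is finite dimensional and $Z$-invariant, then $\Hom_Z(V,L^0(F))$ is finite dimensional, by (1) applied to $V^*\otimes F$. The sum of the images of its elements is a finite dimensional $G$-invariant space containing $V$. This gives (2). The sections in (3) form a $Z$-invariant space, which is finite dimensional by (1) applied to the one-parameter subgroup. So (3) follows from (2).

Finally, a finite dimensional $G$-invariant space $V$ of functions consists of constants, by Lemma \ref{borel} applied to the evaluation map $X\to V^*$. By (2), all $Z$-finite functions are constant. Thus $Z$ is weakly mixing, which is (4).
\end{proof}

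Let $E$ be a $G$-vector bundle of rank $n$, and let $\Fr(E)$ be its bundle of frames $p:\R^n\to E_x$. A representation $\rho:G\to\Gl(n,\R)$ defines the twisted action
$$g*p=g\circ p\circ\rho(g)^{-1}.$$
It commutes with the right action of the centralizer $C$ of $\rho(G)$ in $\Gl(n,\R)$. A \emph{$\rho$-measure} is a probability measure on $\Fr(E)$ that projects to $\mu$ and is invariant and ergodic under the twisted action.

\begin{lemma}\label{unique}
If $m$ and $m'$ are $\rho$-measures, then $m'=mh$ for some $h\in C$. The group $K_m=\{h\in C: mh=m\}$ is compact, and the conditional measure of $m$ on almost every fiber is the invariant measure on one $K_m$-orbit.
\end{lemma}

\begin{proof}
On the relatively independent product of $m$ and $m'$ over $X$, the map $h(p,p')=p^{-1}p'$ is equivariant for conjugation by $\rho(G)$. By Lemma \ref{borel}, almost all its values lie in $C$.

Identify $\Fr(E)$ with $X\times\Gl(n,\R)$, where $X$ is given a compact metrizable topology that generates its Borel sets. For almost every pair, $p$ and $p'$ are generic for $m$ and $m'$, with respect to a fixed unbounded one-parameter subgroup and compactly supported continuous test functions. Then $p'=ph$ is also generic for $mh$, so $m'=mh$. The group $K_m$ is compact because the right action is proper and $m$ is finite. The last claim follows by taking $m'=m$.
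\end{proof}

\section{Lyapunov exponents of the $G$-action}\label{lyap}

In this section and in Theorem \ref{superrigid}, $E$ is a \emph{bounded} $G$-vector bundle of rank $n$. This means that it has a measurable Euclidean norm for which $\|g|_{E_x}\|$ is bounded for $x\in X$ and $g$ in any compact set. We fix an ergodic group $Z$ of symmetries of $E$.

Call $a\in\g$ \emph{neutral} if it is the semisimple element of an $\mathfrak{sl}_2$-triple. Such an element is conjugate to $-a$, and it is diagonalizable over $\R$ in every finite dimensional $G$-module. Let $E=\bigoplus E^\lambda$ be the Oseledets decomposition for $g_t=\exp(ta)$, and let $\Lambda_a\in L^0(\End E)$ act on $E^\lambda$ as multiplication by $\lambda$.

\begin{prop}\label{sigma}
There is a $G$-equivariant Lie algebra homomorphism $\sigma:\g\to L^0(\End E)$, with $Z$-invariant values, such that $\sigma(a)=\Lambda_a$ for every neutral $a$.
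\end{prop}

\begin{proof}
Let $\mathcal B$ be the associative algebra of $G$-finite sections of $\End E$. It contains every $\Lambda_a$, by Lemma \ref{finite}(3). If $V\subset\mathcal B$ is a finite dimensional submodule, then the kernel of the evaluation $V\to\End E_x$ depends equivariantly on $x$. By Lemma \ref{borel} it is constant, hence zero. Therefore $\dim\mathcal B\le n^2$.

Let $D_Y$ be the derivation of $\mathcal B$ defined by $Y\in\g$. If $a$ is neutral and $D_ab=\chi b$, then
$$g_t\,b(x)v=e^{t\chi}\,b(g_tx)\,g_tv .$$
For almost every $x$ there are times tending to $+\infty$, and times tending to $-\infty$, along which $\|b(g_tx)\|$ is bounded. Comparing growth rates in both directions gives $bE^\lambda\subset E^{\lambda+\chi}$. Hence $D_a=\ad\Lambda_a$.

The elements $Y$ for which $D_Y$ is inner form an ideal of $\g$, so all $D_Y$ are inner. Thus $\{(Y,b)\in\g\times\mathcal B:D_Y=\ad b\}$ is a central extension of $\g$, and it has a unique splitting. This gives a unique homomorphism $\sigma:\g\to\mathcal B$ with $D_Y=\ad\sigma(Y)$. It is $G$-equivariant, since $D_Y\sigma(Y')=\sigma([Y,Y'])$. Its values are $Z$-invariant by uniqueness.

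The element $\Lambda_a-\sigma(a)$ is central in $\mathcal B$, so it is fixed by $G$. An element of $G$ that conjugates $a$ to $-a$ changes its sign. Hence it is zero.
\end{proof}

By ergodicity, the representations $\sigma_x$ of $\g$ on $E_x$ are almost all isomorphic to one representation $\rho$ on $\R^n$. After passing to a finite covering, $\rho$ integrates to $G$. Let $W_x$ be the space of linear maps $\R^n\to E_x$ that intertwine $\rho$ and $\sigma_x$, and let $R_x$ be the set of invertible ones. Both $W$ and $R$ are invariant under $Z$ and under the twisted $G$-action, and $R$ is a principal $C$-bundle.

Let $H\subset C$ be the algebraic hull of the twisted action on $R$. This is a minimal real algebraic subgroup to which $R$ has an invariant measurable reduction (see \cite[\S9.2]{Z-book}). The next proof is a version of the invariance principle of Furstenberg and Ledrappier \cite{Led}.

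\begin{prop}\label{amenable}
The group $H$ is amenable.
\end{prop}

\begin{proof}
With the twisted action, $W$ is a bounded bundle, being a subbundle of $\Hom(\R^n,E)$. The function
$$\ell(g)=\int_X\bigl(\log^+\|g|_{W_x}\|+\log^+\|(g|_{W_x})^{-1}\|\bigr)\,d\mu(x)$$
is subadditive and locally bounded. For neutral $a$, each element of $W_x$ maps the $\lambda$-eigenspace of $\rho(a)$ into $E^\lambda_x$. So all Lyapunov exponents on $W$ vanish, and $\ell(\exp ta)=o(|t|)$. A maximal split abelian subalgebra of $\g$ is spanned by neutral elements. The Cartan decomposition then gives $\ell(g)=o(|g|)$, where $|g|$ is a word length.

Let $\nu$ be normalized Haar measure on a compact neighborhood of $e\in G$. On the bundle of complete flags of $W$, let $m_0$ be the measure over $\mu$ that is rotation invariant on the fibers, and put $m_k=\nu^{*k}*m_0$. The relative entropy satisfies $D(gm_0\,|\,m_0)\le c\,\ell(g)$ for a constant $c$. Set
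$$I_k=\int D(gm_k\,|\,m_{k+1})\,d\nu(g),\qquad
f(j,k)=\int D(m_k\,|\,h^{-1}m_0)\,d\nu^{*j}(h).$$
Since $m_{k+1}=\int gm_k\,d\nu(g)$, we have
$$\int D(gm_k\,|\,h^{-1}m_0)\,d\nu(g)=I_k+D(m_{k+1}\,|\,h^{-1}m_0).$$
Thus $f(j+1,k)=I_k+f(j,k+1)$, and $\sum_{k<N}I_k\le f(N,0)=o(N)$.

By Pinsker's inequality, $\int\|gm_k-m_{k+1}\|\,d\nu(g)\to0$ along a subsequence. The probability measures on the flag bundle that project to $\mu$ form a weakly compact set, so we may assume that $m_k\to m$ and $m_{k+1}\to m'$ along it. By lower semicontinuity, $gm=m'$ for $\nu$-almost every $g$. The stabilizer of $m$ therefore has positive Haar measure, and it is all of $G$.

The general linear group acts on the probability measures on the complete flag variety with locally closed orbits and amenable algebraic stabilizers \cite[\S3.2]{Z-book}. Hence the algebraic hull of $W$ is amenable. But $W$ is associated to $R$ by the faithful representation of $C$ on the commutant of $\rho$ given by left multiplication. So $H$ is amenable.
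\end{proof}

\section{Superrigidity from an ergodic centralizer}\label{super}

A vector or affine $G$-bundle is \emph{Euclidean} if its fibers have Euclidean metrics preserved by $G$. Give $G$ a probability measure equivalent to Haar measure. For a section $s$ of such a bundle, put
$$\delta s(g,x)=(gs)(x)-s(x).$$
This is an element of $L^0(G\times X;F)$, where $F$ is the underlying vector bundle. It vanishes exactly when $s$ is invariant. Bounded subsets of $L^0$ are understood in the sense of topological vector spaces, that is, as sets bounded in probability. The first lemma is a vector valued form of a result of Schmidt \cite{Schmidt}.

\begin{lemma}\label{closed}
Suppose that $G$ is strongly ergodic on $X$, and let $F$ be a Euclidean $G$-vector bundle. Then $\delta$ is a topological isomorphism from $L^0(F)/L^0(F)^G$ onto a closed subspace of $L^0(G\times X;F)$.
\end{lemma}

\begin{proof}
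The quotient is metrizable and complete. So it is enough to prove that $\delta\phi_j\to0$ implies $\phi_j\to0$ modulo invariant sections.

First let the $\phi_j$ be real functions with median zero. If they do not tend to zero, then after passing to a subsequence and changing signs, $\mu\{\phi_j>\varepsilon\}\ge\varepsilon$ for some $\varepsilon>0$. We have
$$\int_0^\varepsilon|\delta 1_{\{\phi_j>t\}}|\,dt\le\min(|\delta\phi_j|,\varepsilon).$$
Hence there are sets $B_j=\{\phi_j>t_j\}$ with $\varepsilon\le\mu(B_j)\le1/2$ and $\delta1_{B_j}\to0$. Along a subsequence, $\mu(gB_j\triangle B_j)\to0$ for all $g$ in a conull subgroup, hence for all $g$. This contradicts strong ergodicity.

In general, $F=F_0\oplus F_1$ orthogonally, where $F_0\cong X\times\R^k$ is spanned by the invariant sections. It remains to treat $F=F_1$. By the scalar case, $|\phi_j|-r_j\to0$ for some constants $r_j\ge0$. Suppose that $r_j\ge\varepsilon$ along a subsequence, and let $\psi_j$ be the radial retraction of $\phi_j/r_j$ to the unit ball. Then $|\psi_j|\to1$ and $\delta\psi_j\to0$. Every weak limit of $(\psi_j)$ in $L^2$ is invariant, so $\psi_j\to0$ weakly. By the scalar case again, the function $\langle\psi_i,\psi_j\rangle$ is close in measure to its integral when $i$ and $j$ are large. We can therefore select $\operatorname{rank}F+1$ of these sections that are nearly orthonormal at most points, which is impossible.
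\end{proof}

The second lemma uses the argument of Moore and Schmidt \cite{MS}. It does not require strong ergodicity.

\begin{lemma}\label{fixed}
Let $\A$ be a Euclidean affine $G$-bundle, and let $Z$ be an ergodic group of isometric symmetries of $\A$. If $\{zs-s:z\in Z\}$ is bounded for some section $s$, then $\A$ has a $G$-invariant section.
\end{lemma}

\begin{proof}
Give $\A$ the measure defined by $\mu$ and Lebesgue measure on the fibers. The function $\gamma(v)=e^{-|v-s(x)|^2}$, $v\in\A_x$, satisfies $\inf_z\langle z\gamma,\gamma\rangle>0$ in $L^2(\A)$. So the vector $\psi$ of least norm in the closed convex hull of $Z\gamma$ is nonzero, nonnegative and $Z$-invariant. By ergodicity it is nonzero on almost every fiber. Its fiberwise convolution with a Gaussian is continuous and vanishes at infinity. The circumcenter of the set where this convolution is maximal is a $Z$-invariant section.

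By ergodicity and Lemma \ref{finite}(1), the $Z$-invariant sections form a finite dimensional Euclidean affine space. The group $G$ acts on it continuously by isometries, and so it acts trivially.
\end{proof}

In the next result the symmetries are not assumed to be isometric.

\begin{prop}\label{affine}
Suppose that $G$ is strongly ergodic on $X$. If the group of affine symmetries of a Euclidean affine $G$-bundle $\A$ is ergodic, then $\A$ has a $G$-invariant section.
\end{prop}

\begin{proof}
We use induction on the rank of the underlying vector bundle $F$. Let $Z$ be the group of all affine symmetries, and let $\dot z$ be the linear part of $z\in Z$. By Lemma \ref{closed}, the space
$$\mathcal H=L^0(G\times X;F)/\delta L^0(F)$$
is Hausdorff. Fix a section $s$, and let $\xi\in\mathcal H$ be the class of $\delta s$. It does not depend on $s$, so $\dot z\xi=\xi$ for all $z$. The finite dimensional algebra $\mathcal E=L^0(\End F)^G$ also acts on $\mathcal H$. The left ideal $\mathcal I=\{b\in\mathcal E:b\xi=0\}$ is invariant under conjugation by $Z$.

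Suppose first that $\mathcal I\neq0$, and let $(b_i)$ be a basis of it. The proper subbundle $F'=\bigcap\ker b_i$ is invariant under $G$ and $Z$. The orthogonal projection onto $F'^\perp$ is a polynomial without constant term in $\sum b_i^*b_i$, so it belongs to $\mathcal I$. This means that $\A/F'$ has a $G$-invariant section $t$. Its preimage is a $G$-invariant affine subbundle $\A'$ with underlying bundle $F'$. For $z\in Z$, the difference $zt-t$ is a $G$-invariant section of $F/F'\cong F'^\perp$. Following $z$ by the opposite translation, we get a symmetry of $\A'$ that covers the same map of $X$. The induction hypothesis now applies to $\A'$.

Suppose from now on that $\mathcal I=0$. The fiberwise polar decomposition gives $\dot z=u_zb_z$, where $b_z\in\mathcal E$ and $u_z$ is an isometric symmetry of $F$. The class $b_z\xi=u_z^{-1}\xi$ has a representative whose norm has the same distribution as $|\delta s|$. These classes therefore form a bounded subset of the finite dimensional Hausdorff space $\mathcal E\xi\cong\mathcal E$. It follows that the norms of all the $\dot z$ are uniformly bounded. So $Z$ acts through a relatively compact group on the finite dimensional space of $G$-invariant fields of quadratic forms on $F$. After averaging the metric, we may assume that $Z$ is isometric.

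Now the elements $\delta(zs-s)=\dot z\,\delta s-\delta s$ form a bounded set. By Lemma \ref{closed}, the sections $zs-s$ are bounded modulo $G$-invariant sections. The splitting $F=F_0\oplus F_1$ used in that lemma is $Z$-invariant, and $\A$ is the fiber product of $\A/F_0$ and $\A/F_1$. Lemma \ref{fixed} gives a $G$-invariant section of $\A/F_0$.

It remains to treat the case $F=F_0=X\times\R^k$, where each $\dot z$ is a constant orthogonal matrix. Consider the affine bundle over $X\times X$ with fibers $(\A_x\times\A_y)/\R^k$, where $\R^k$ acts diagonally. The constants cancel in this bundle, so the $Z$-orbit of the section $(s,s)$ is bounded. By Lemmas \ref{finite}(4) and \ref{fixed}, it has a $G$-invariant section. If $c:G\times X\to\R^k$ is the cocycle of $\A$, this says that
$$c(g,x)-c(g,y)=\Phi(gx,gy)-\Phi(x,y)$$
for a measurable map $\Phi$. The function $\Phi(x,y)+\Phi(y,w)-\Phi(x,w)$ is $G$-invariant on $X^3$, hence constant. Fix a typical $w$ and put $\phi(x)=\Phi(x,w)$. Then $c(g,x)-\phi(gx)+\phi(x)$ does not depend on $x$. It is a measurable homomorphism $G\to\R^k$, so it vanishes. Thus $\phi$ defines an invariant section.
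\end{proof}

\begin{thm}\label{superrigid}
Suppose that $G$ is strongly ergodic on $X$, and that the bounded $G$-vector bundle $E$ has an ergodic group of symmetries. Then $\Fr(E)$ carries a $\rho$-measure for some representation $\rho$ of a finite covering of $G$.
\end{thm}

\begin{proof}
Let $Z$, $\rho$, $R$ and $H$ be as in Section \ref{lyap}, and let $R_H\subset R$ be an invariant $H$-reduction. By Proposition \ref{amenable}, $H=K\ltimes T$, where $K$ is a maximal compact subgroup and $T$ is the largest connected normal subgroup that is triangularizable over $\R$. We claim that $T$ is trivial.

Suppose not. Then $T'=[T,T]$ is a proper connected unipotent subgroup of $T$, and $T/T'$ is a vector group. The group $H$ acts on $H/KT'\cong T/T'$ by isometries of a Euclidean metric. Hence $\A=R_H/KT'$ is a Euclidean affine $G$-bundle.

For $z\in Z$, the set $zR_H$ is another invariant $H$-reduction. Its position relative to $R_H$ is a $G$-invariant map from $X$ to the countably separated space $H\backslash C/H$, so it is a constant $HcH$. Then $\{p\in R_H:pc\in zR_H\}$ is an invariant reduction to $H\cap cHc^{-1}$. By minimality, $c$ normalizes $H$, and $zR_H=R_Hc$. The maximal compact subgroups of $H$ are conjugate, so we may choose $c$ to normalize $K$ too. The map $p\mapsto z(p)c^{-1}$ then induces an affine symmetry of $\A$ that covers the same map of $X$ as $z$.

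By Proposition \ref{affine}, $R_H$ has an invariant reduction to $KT'$. The groups $K$ and $T'$ are algebraic, so the Zariski closure of $KT'$ has smaller dimension than $H$. This contradiction proves the claim.

Thus $H$ is compact. Haar measure on the fibers of $R_H$ defines an invariant probability measure over $\mu$, and almost every ergodic component of it is a $\rho$-measure.
\end{proof}

\section{Geometry of invariant measures on the frame bundle}\label{geom}

We first need Ratner's theorem for simple groups on a manifold that is only locally modelled on a Lie group. We follow \cite{Eins}, replacing the stabilizer of the measure by a Lie algebra, since the vector fields involved may be incomplete.

\begin{prop}\label{ratner}
Let $\fp$ be a Lie algebra of smooth vector fields on a manifold $P$ such that the evaluation $\fp\to T_pP$ is an isomorphism at every point. Suppose that $G$ acts on $P$ with infinitesimal generators in $\fp$, and that $m$ is an ergodic invariant probability measure. Put
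$$\fl=\Bigl\{v\in\fp:\int vf\,dm=0\ \text{ for all } f\in C_c^\infty(P)\Bigr\}.$$
Then $\fl$ is a unimodular subalgebra containing the generators of $G$, and $m$ is a smooth positive measure on one leaf $Q$ of the foliation defined by $\fl$.
\end{prop}

\begin{proof}
Clearly $\fl$ is a subalgebra that contains the generators. It is thus a submodule of the $G$-module $\fp$, and we choose an invariant complement $\fr$. Write $e^v$ for the time one map of $v\in\fp$, on its open domain of definition. Then $g\circ e^v=e^{g_*v}\circ g$, with equality of domains.

In a foliated chart for $\fl$, the conditional measures of $m$ on almost all plaques satisfy the equations that define $\fl$. If we write such a measure as a distribution $\phi$ times the volume determined by a basis of $\fl$, the equations read
\begin{equation}\label{density}
v\phi=\operatorname{tr}(\ad_\fl v)\,\phi,\qquad v\in\fl .
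\end{equation}
So $\phi$ is smooth and positive.

The leaves are $G$-invariant. Suppose that all of them are null; we will reach a contradiction. Fix a nontrivial unipotent one-parameter subgroup $u_t$. Choose a compact set $\Omega_1$, with $m(\Omega_1)>0.9$, of points that are generic for $u_t$ with respect to $C_c(P)$. Choose $T_0$ and a set $\Omega\subset\Omega_1$ of positive measure whose orbits spend at least $0.8$ of $[0,T]$ in $\Omega_1$, for every $T\ge T_0$.

Take a foliated chart $B\times\Sigma$ that meets $\Omega$ in positive measure. The transverse measure has no atoms, so uncountably many slices $\Omega_\tau\subset B$ have positive Lebesgue measure. By separability, there are such a $\tau$ and points $\tau_j\to\tau$, $\tau_j\neq\tau$, with $1_{\Omega_{\tau_j}}\to1_{\Omega_\tau}$ in $L^1(B)$. Send a point $x$ of the plaque $\tau$ to the point $e^vx$ of the plaque $\tau_j$ for which $v\in\fr$ is small. By the implicit function theorem, these maps tend to the identity of $B$ in $C^1$ on compact sets. Hence there are
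$$x_j\in\Omega,\qquad y_j=e^{v_j}x_j\in\Omega,\qquad 0\ne v_j\in\fr,\quad v_j\to0 .$$

We claim that for every small $\varepsilon>0$ there are $x,y\in\Omega_1$ and a $u_t$-fixed $w\in\fr$ with $y=e^wx$ and $0<|w|\le\varepsilon$. This is clear if infinitely many $v_j$ are fixed. Otherwise let $T_j$ be the first positive time at which the polynomial $v_j(t)=(u_t)_*v_j$ has norm $\varepsilon$. Then $T_j\to\infty$, and a subsequence of the polynomials $s\mapsto v_j(sT_j)$ converges to a nonzero polynomial $v(s)$. Its values are fixed, since
$$(u_t)_*v(s)=\lim v_j(sT_j+t)=v(s).$$
The set of $s\in[0,1]$ for which $u_{sT_j}x_j$ and $u_{sT_j}y_j$ both lie in $\Omega_1$ has measure at least $0.6$. Choose $s_j$ in this set and away from the zeros of $v$, and pass to a limit. This proves the claim.

Let $f\in C_c^\infty(P)$. For small $\varepsilon$, the function $f\circ e^w$ has compact support in the domain of $e^w$. Since $u_ty=e^wu_tx$ and both points are generic, $\int f\circ e^w\,dm=\int f\,dm$. Let $\varepsilon\to0$ along a sequence for which $w/|w|$ converges, say to $w_0\in\fr$. We obtain $\int w_0f\,dm=0$ for all $f$. So $0\neq w_0\in\fl\cap\fr$, a contradiction.

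By ergodicity, one leaf $Q$ carries $m$. Equation \eqref{density} holds on each of its plaques, as one sees by using transverse cutoffs that shrink to the plaque. Thus $m$ has a smooth positive density $\phi$ on $Q$. As $G$ is perfect, it preserves the volume determined by $\fl$. Hence $\phi$ is constant, and \eqref{density} shows that $\fl$ is unimodular.
\end{proof}

We now return to $M$. Let $\pi:\Fr(TM)\to M$ be the projection. The solder form $\theta$ and the connection form of $\nabla$ together give a parallelism $\eta$ of $\Fr(TM)$ with values in $\fw=\R^n\oplus\mathfrak{gl}(n,\R)$. We identify $v\in\fw$ with the vector field $\eta^{-1}(v)$, and we also write $\theta$ for the projection $\fw\to\R^n$. If $\mathsf T_p$ and $\mathsf R_p$ are the torsion and the curvature in the frame $p$, then
\begin{equation}\label{structure}
\eta_p[(x,\alpha),(y,\beta)]=\bigl(\alpha y-\beta x-\mathsf T_p(x,y),\ [\alpha,\beta]-\mathsf R_p(x,y)\bigr).
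\end{equation}

\begin{lemma}\label{level}
Every $\rho$-measure $m$ on $\Fr(TM)$ is carried by a closed submanifold $P$ that is invariant under the twisted action. There is a subspace $\fp\subset\fw$ whose restriction to $P$ satisfies the hypotheses of Proposition {\rm\ref{ratner}} for this action.
\end{lemma}

\begin{proof}
For $Y\in\g$, let $j_p(Y)$ be the value of $\eta_p$ on the corresponding generator of the untwisted action. Let $\kappa_0(p)$ be the pair formed by $j_p$ and the bracket \eqref{structure}. Define inductively
$$\kappa_{r+1}(p)=\bigl(\kappa_r(p),\ v\mapsto(v\kappa_r)(p)\bigr),\qquad v\in\fw .$$
Each $\kappa_r$ takes values in a finite dimensional module for $G\times\Gl(n,\R)$, algebraic in the second factor, and $\kappa_r(gph^{-1})=(g,h)\kappa_r(p)$. By Lemma \ref{borel}, $\kappa_r$ is $m$-almost everywhere equal to a vector $w_r$ that is fixed by all the elements $(g,\rho(g))$. So the closed set $P_r=\kappa_r^{-1}(w_r)$ is invariant and carries $m$, and $U_r=\pi(P_r)$ is dense in $M$.

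Let $H_r$ and $O_r$ be the stabilizer and the orbit of $w_r$ under $\Gl(n,\R)$. By density, $\kappa_r$ takes values in the closure of $O_r$, in which $O_r$ is open. Therefore $U_r$ is open, $P_r$ is a smooth principal $H_r$-bundle over $U_r$, and $TP_r=\ker d\kappa_r$.

The algebraic groups $H_r$ decrease, so $H_r=H_{r+1}$ for some $r$. Then $P_{r+1}$ is closed and dense in $P_r$, so the two are equal. Call this manifold $P$. Since $\kappa_{r+1}$ is constant on $P$, the space $\fp=\eta(T_pP)$ does not depend on $p\in P$. Since $\kappa_0$ is constant on $P$, the space $\fp$ is closed under brackets on $P$ and contains the generators $j_p(Y)-\rho(Y)$ of the twisted action.
\end{proof}

\begin{thm}\label{geometric}
Suppose that $\Fr(TM)$ carries a $\rho$-measure $m$. Then the support $Q$ of $m$ is a smooth connected principal $K_m$-bundle over all of $M$. It has the form $L/\Gamma$, where $\Gamma$ is a cocompact lattice in a connected Lie group $L$ and $m$ is the invariant measure. The twisted action of $G$ and the action of the identity component $K$ of $K_m$ are given by left translations. In particular, the $G$-action on $M$ is a double coset action.
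\end{thm}

\begin{proof}
Let $P$, $\fl\subset\fw$ and the leaf $Q$ be given by Lemma \ref{level} and Proposition \ref{ratner}. The group $K_m$ preserves $m$, so it fixes the vectors $w_r$ and preserves $P$, $\fl$ and $Q$. Its Lie algebra $\fk$ is contained in $\fl$.

The map $\pi|_Q$ has constant rank and conull image, so it is a submersion onto an open set $U$. The conditional measures of $m$ have full support in the fibers of $\pi|_Q$. By Lemma \ref{unique}, almost every fiber is then one $K_m$-orbit. Thus $Q/K_m\to U$ is a local diffeomorphism that is injective over almost every point, hence a diffeomorphism. In particular $\ker\theta|_\fl=\fk$. The volume of a frame, measured by $\mu$, is invariant under the twisted action, so it is constant on $Q$.

The main point is that $U=M$. It suffices to show that if $c:[0,1]\to M$ is a smooth path with $c([0,1))\subset U$, then $c(1)\in U$. Fix a $K_m$-invariant inner product on $\fl$. Lift $c|_{[0,1)}$ to a path $q$ in $Q$ whose velocity $v(t)=\eta(\dot q(t))\in\fl$ is orthogonal to $\fk$. Define $A(t)\in\Aut(\fl)$ by
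$$A'=-\ad(v)A,\qquad A(0)=I,$$
and consider the linear maps
$$e_t=q(t)\circ\theta\circ A(t):\ \fl\longrightarrow T_{c(t)}M .$$

We first show that $e_t$ extends continuously to $t=1$. For $u\in\fl$, write $A(t)u=(y,\beta)$ and put $Y=qy=e_tu$ and $B=q\beta q^{-1}$. By \eqref{structure}, the equation for $A$ becomes the transport equation for Killing fields,
$$\nabla_{\dot c}Y=B\dot c+\mathsf T(\dot c,Y),\qquad\nabla_{\dot c}B=\mathsf R(\dot c,Y).$$
This is a linear system with continuous coefficients on the closed interval $[0,1]$, so its solutions extend.

Next we show that $e_1$ is surjective. Orient $TM$ along $c$, and let $\omega_t\in\Lambda^n\fl^*$ be the pullback by $e_t$ of the volume form. The frames $q(t)$ have constant volume, so $\omega_t=A(t)^*\omega_0$ for $t<1$. As $\fl$ is unimodular, we can identify $\Lambda^n\fl^*$ with $\Lambda^k\fl$, $k=\dim\fk$, equivariantly for all $A(t)$. Then $\omega_0$ becomes a generator of $\Lambda^k\fk$. For $0\ne\alpha\in\fk$, the operator $\ad\alpha$ is skew symmetric, and it is nonzero because it acts on $\fl/\fk=\R^n$ as $\alpha$. So the Killing form of $\fl$ is negative definite on $\fk$. The quadratic form that it induces on $\Lambda^k\fl$ therefore takes the same nonzero value at all $\omega_t$, $t<1$. By continuity, $\omega_1\neq0$.

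Since all the $e_t$, $0\le t\le1$, are surjective, there is a bounded continuous path $u(t)\in\fl$ with $e_tu(t)=\dot c(t)$. Then $v=Au+w$ with $w(t)\in\fk$, and
$$A'=-A\ad(u)-\ad(w)A .$$
As $\ad(w)$ is skew symmetric, Gronwall's inequality bounds the Hilbert--Schmidt norms of $A$ and $A^{-1}$. It follows that $|v|\le|Au|$ is bounded. The maps $q(t)\circ\theta=e_tA(t)^{-1}$ are bounded too, and the frames $q(t)$ have constant volume, so they remain in a compact subset of $\Fr(TM)$. Hence $q(t)$ converges as $t\to1$. The limit lies in the closed set $P$, and a foliated chart around it shows that it lies in the leaf $Q$. Thus $c(1)\in U$.

So $U=M$, and $Q$ is compact and equal to the support of $m$. The fields of $\fl$ are now complete on $Q$. They generate a connected Lie group $L$ of diffeomorphisms, which preserves $m$ and is transitive with a discrete cocompact stabilizer $\Gamma$. It contains the commuting actions of $G$ and $K$. Finally, $K\backslash L/\Gamma=Q/K$ is a finite covering of $Q/K_m=M$.
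\end{proof}

\section{Proofs of Theorems A and B}\label{AB}

\begin{proof}[Proof of Theorem {\rm B}]
Let $X$ be the inverse limit of the tower, and let $E$ be the pullback of $TM$ to $X$. This bundle is bounded, because $M$ is compact, and the leafwise derivatives of the hidden symmetries form an ergodic group of symmetries of it. Theorem \ref{superrigid} gives a $\rho$-measure $\widetilde m$ on $\Fr(E)$. Its image $m$ in $\Fr(TM)$ is a $\rho$-measure. By Theorem \ref{geometric}, we have a double coset action.

It remains to prove arithmeticity. By Lemma \ref{unique}, the $G$-space $\widetilde X=(\Fr(E),\widetilde m)$ is a compact group extension of $X$, and every hidden symmetry lifts to it after a right translation. So the group $\widetilde Z$ of measure preserving automorphisms of $\widetilde X$ that commute with $G$ is ergodic. Also, each element of $G$ has finite entropy on $\widetilde X$. Indeed, its entropy on $M$ is finite, and entropy is unchanged by finite extensions, by their inverse limits and by compact group extensions.

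Suppose that some irreducible factor of $\overline\Gamma$ is not arithmetic. By Margulis' arithmeticity theorem, there is a simple factor $S$ of $\overline L$, of real rank one, in which $\Gamma$ projects to a nonarithmetic lattice $\Delta$. By his commensurator theorem, $\Delta$ has finite index in its commensurator $\Delta^*$ in $S^*=\Aut(S)$ (see \cite[Chapter IX]{Margulis}). The image of $G$ in $S$ is nontrivial by ergodicity. Since $S$ has rank one, the centralizer $C^*$ of this image in $S^*$ is compact. Let $\varphi:\widetilde X\to L/\Gamma\to S/\Delta$ be the natural map. For $z\in\widetilde Z$, put $\varphi_z=\varphi\circ z$, and let $\overline\varphi_z$ be its composition with the projection to
$$Y=C^*\backslash S^*/\Delta^* .$$

Given $z_1,\dots,z_k$, the joint distribution of the maps $\varphi_{z_i}$ is an ergodic $G$-invariant measure on $(S/\Delta)^k$. By Ratner's theorem \cite{Ratner}, it is the invariant measure on an orbit of a connected group $J\subset S^k$ that contains the diagonal image of $G$. This group projects onto each factor.

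If $k=2$, then either $J=S\times S$ or $J$ is the graph of conjugation by some $\tau\in C^*$. In the second case the orbit is $\{(x\Delta,\tau x\tau^{-1}r\Delta):x\in S\}$ for some $r\in S$. It has finite volume, so $\tau^{-1}r\in\Delta^*$, and therefore $\overline\varphi_{z_1}=\overline\varphi_{z_2}$.

Consequently, if $\overline\varphi_{z_1},\dots,\overline\varphi_{z_k}$ are distinct, then $J$ projects onto each pair of factors. Since $S$ is simple, $J=S^k$, and the maps $\varphi_{z_i}$ are independent. For neutral $a$, the element $\exp a$ has positive entropy on $S/\Delta$, so the finiteness of entropy bounds $k$. Thus $\widetilde Z$ permutes a finite family $\overline\varphi_{z_1},\dots,\overline\varphi_{z_k}$ of independent, essentially nonconstant maps to $Y$. For a suitable bounded function $f$ on $Y$, the sum $\sum f\circ\overline\varphi_{z_i}$ is $\widetilde Z$-invariant and not constant. This contradicts the ergodicity of $\widetilde Z$.
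\end{proof}

\begin{proof}[Proof of Theorem {\rm A}]
A $C^1$ diffeomorphism $z$ that commutes with $G$ has constant Jacobian by ergodicity, so it preserves $\mu$. The first assertion is therefore Theorem B for the constant tower.

By Lemma \ref{unique}, $zm=mh$ for some $h\in C$. Hence $\widehat z(p)=z(p)h^{-1}$ is a homeomorphism of $Q=L/\Gamma$ that covers $z$, preserves $m$ and commutes with $G$. Apply Proposition \ref{ratner} to the measure defined by $m$ on the graph of $\widehat z$ in $Q\times Q$. This measure is the invariant measure on an orbit of a subalgebra of $\fl\oplus\fl$. The subalgebra projects onto both factors, because both marginals are $m$. It meets each factor trivially, because its flows preserve the graph of a bijection. It is thus the graph of an automorphism of $\fl$, and $\widehat z$ intertwines the corresponding flows. This means that $\widehat z$ is affine.
\end{proof}

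\section{Proof of Theorem C}\label{C}

Theorem A applies to the $G$-action, and we keep the notation of its proof. For $z\in G'$, write $zm=mh_z$ with $h_z\in C$. The measures $m$ and $zm$ have the same stabilizer $K_m$, so $h_z$ belongs to the normalizer $N$ of $K_m$ in $C$. The map $z\mapsto h_zK_m$ is a homomorphism $G'\to N/K_m$, and it is continuous because $zQ=Qh_z$. By Levi's theorem it lifts to a homomorphism $\rho':G'\to N$. The identity component of $\Aut(K_m)$ is compact and $G'$ has no compact factors, so $\rho'(G')$ centralizes $K_m$.

The formula $p\mapsto z(p)\rho'(z)^{-1}$ therefore defines a smooth $G'$-action on $Q$ that covers the given one and commutes with $G$ and $K_m$. Each of its generators is a $G$-invariant vector field on $Q$. In the trivialization $TQ=Q\times\fl$, such a field is an equivariant map $Q\to\fl$, which is constant by Lemma \ref{borel}. So $G'$ acts through $L$, and the covering $K\backslash L/\Gamma\to M$ is equivariant for $G\times G'$. \qed

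\section{Further results and consequences}\label{further}

\begin{proof}[Proof of Proposition {\rm\ref{examples}}]
The Killing form of $\fl$ is definite on $\fk$, so it induces a $G$-invariant pseudoRiemannian metric on $K\backslash L/\Gamma$. By strong approximation, the inverse limit of a cofinal tower of congruence coverings is $K\backslash\mathbf H(\mathbb A)/\mathbf H(\Q)$, where $\mathbb A$ is the ring of adeles. The finite adelic points of $\mathbf H$ act on it by hidden symmetries. They act ergodically, because $\mathbf H(\Q)$ is dense in $L$. By Clozel's theorem \cite{Clozel}, every noncompact simple factor of $L$ has a spectral gap on $L^2_0(\mathbf H(\mathbb A)/\mathbf H(\Q))$. Some tensor power of this representation of $L$ is then tempered (see \cite{Cowling}). So the nonamenable group $G$, whose image is closed, has a spectral gap as well.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{subgroup}}]
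After passing to a finite covering of $G_1$, Zimmer's superrigidity theorem, in the form \cite[Theorem 1.4]{FM}, shows that the derivative cocycle is cohomologous to the product of a representation $\rho$ and a cocycle into a compact group centralizing it. Hence $\Fr(TM)$ carries a $\rho$-measure $m$ for $G_1$. By the Howe--Moore theorem, $m$ is also ergodic for the given subgroup. Theorem \ref{geometric}, applied to that subgroup, shows that the support $Q$ of $m$ is a smooth principal bundle over $M$ with compact structure group $K_m$. By Lemma \ref{unique}, applied to $G_1$, this group centralizes $\rho(G_1)$.

The antisymmetrization map $\Hom(\R^n,\fk)\to\Hom(\Lambda^2\R^n,\R^n)$ is injective, since $K_m$ is compact. Choose a complement to its image that is invariant under the reductive group $\rho(G_1)K_m$. There is exactly one connection on $Q$ whose torsion takes values in this complement. The twisted action of $g\in G_1$ is an automorphism of the principal bundle $Q$ that pulls $\theta$ back to $\rho(g)\theta$. By uniqueness, it preserves this connection. So $G_1$ preserves the associated linear connection on $M$, and Theorem \ref{geometric} applies to $G_1$.
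\end{proof}

\end{document}
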